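# Every Lie group is the automorphism group of a bounded domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** H. Cartan proved that the automorphism group of a bounded domain is a real Lie group. We prove the converse. Every $d$-dimensional Lie group with at most countably many components is the full automorphism group of a bounded, hyperconvex, complete hyperbolic domain in $\mathbb C^{3d+3}$. In $\mathbb C^{3d+4}$ the boundary can be taken real-analytic and strictly pseudoconvex outside one point. This answers a question of Shabat and Tumanov and proves a conjecture of Winkelmann.

## 1. Introduction

By Cartan's theorem, the group $\operatorname{Aut}(D)$ of a bounded domain $D\subset\mathbb C^N$, with the compact-open topology, is a real Lie group with at most countably many components. The best previous results on the converse are as follows.

* Bedford–Dadok [BD] and Saerens–Zame [SZ] realized every **compact** Lie group on a bounded strictly pseudoconvex domain.
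* Tumanov–Shabat [TS] realized every **connected linear** Lie group on a bounded domain; see [W2] for the boundary extension step. More recently they treated some non-linear groups [ST1], and then all connected covers of identity components of self-adjoint real algebraic groups. This includes all **connected semisimple** groups [ST2].
* For complex **manifolds**, Winkelmann [W2] and Kan [K] realized every **connected** Lie group on a complete hyperbolic Stein manifold. Winkelmann [W1] realized every **countable discrete** group on a Riemann surface.

Two problems remained. Shabat and Tumanov [ST1, ST2] ask whether every Lie group occurs for a bounded domain, which was open even for connected groups. Winkelmann [W2, §1.1] conjectured that his theorem on manifolds holds for all Lie groups with countably many components. We settle both.

**Theorem.** *Let $G$ be a real Lie group of dimension $d\ge0$ with at most countably many components, and let $N\ge 3d+3$. There is a bounded domain $D\subset\mathbb C^N$ such that:*

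1. *$\operatorname{Aut}(D)\cong G$ as Lie groups, and the action is free and proper, with totally real orbits;*
2. *$D$ is hyperconvex (hence Stein) and complete Kobayashi hyperbolic;*
3. *if $N\ge 3d+4$, then $\partial D$ is real-analytic and strictly pseudoconvex at every point other than the origin.*

**Corollary.** *A topological group is the automorphism group of a bounded domain if and only if it is a Lie group with at most countably many components. Every countable group is the automorphism group of a bounded pseudoconvex domain in $\mathbb C^3$.*

The exceptional point in (3) cannot be avoided in general. By the Wong–Rosay theorem, a bounded strictly pseudoconvex domain with non-compact automorphism group is biholomorphic to the ball. We do not claim that the dimensions are optimal.

**Method.** The starting point is an idea of Fu, Isaev and Krantz [FIK, Theorem 2]. They take an unbounded model with visible symmetries and make it bounded by a Cayley-type map. This map multiplies the fibre coordinate by a zero-free holomorphic function that decays at infinity, and infinity becomes a single singular boundary point. In [FIK, Theorem 1] they compute an automorphism group from invariants of the boundary.

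We construct such a Cayley-type map for an arbitrary Lie group, without using any linear representation of it. Section 3 builds the model. Section 4 produces the decaying factor, by exponentiating a holomorphic version of a word length on $G$. Sections 5 and 6 give the bounded realization. Section 7 removes extra automorphisms by a generic choice of boundary, following the strategy of [BD, SZ, W2]. Thickening by a ball with trivial action also appears in [ST2].

## 2. Results used

In (H) and (S), $W$ is a Stein manifold of dimension $n$ with a nowhere vanishing holomorphic $n$-form $\nu$. We put $dV=i^{n^2}\nu\wedge\bar\nu$, and $\phi$ is plurisubharmonic (psh).

**(H)** (Hörmander, Demailly; [D, Ch. VIII].) Suppose $i\partial\bar\partial\phi\ge\Omega$ for a Kähler form $\Omega$. Let $\alpha$ be a smooth $\bar\partial$-closed $(0,1)$-form for which the right side below is finite. Then $\bar\partial v=\alpha$ is solvable, and the solution of least norm in $L^2(e^{-\phi}dV)$ satisfies
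$$\int|v|^2e^{-\phi}dV\le\int|\alpha|_\Omega^2e^{-\phi}dV .$$

**(S)** (Skoda [S]; [D, Ch. VIII, §9].) Let $\Delta=(\Delta_I)$ be finitely many holomorphic functions with $\int|\Delta|^{-2(n+2)}e^{-\phi}dV<\infty$. Then there are holomorphic functions $b_I$ with
$$\sum b_I\Delta_I=1,\qquad \int|b|^2|\Delta|^{-2(n+1)}e^{-\phi}dV<\infty .$$

**(B)** Let $D\subset\mathbb C^N$, $N\ge2$, be a bounded pseudoconvex domain whose boundary is real-analytic and strictly pseudoconvex near $p,p'\in\partial D$.

* The Kobayashi distance from a fixed point to $x$ tends to $\infty$ as $x\to p$ [FR].
* If $f\in\operatorname{Aut}(D)$ and there are $p_j\to p$ with $f(p_j)\to p'$, then $f$ extends holomorphically to a neighbourhood of $p$. This follows from [FR] and the regularity and reflection theorems for CR maps; see [W2, "Extension through the boundary"].

We also use the following classical facts:

* Radó's theorem;
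* Mergelyan's theorem on rational approximation on compact plane sets with finitely many complementary components;
* the triviality of holomorphic vector bundles over open Riemann surfaces;
* the theorems of Grauert and Whitney that a real-analytic manifold has a closed analytic embedding in a Euclidean space, and that analytic functions are dense in the strong (Whitney) $C^2$ topology [H, Ch. 2, §5].

"Invariant" means $G$-invariant. A set is *$G$-compact* if it equals $GL$ for a compact set $L$. Invariant functions are identified with functions on the orbit space.

## 3. The model

### A ladder

Put
$$S=\{|\operatorname{Im}z|<2\}\setminus\mathbb Z,\qquad 
\Lambda=\{|\operatorname{Im}z|=1\}\cup\{\operatorname{Re}z\in\tfrac12+\mathbb Z,\ |\operatorname{Im}z|\le1\}.$$
The ladder $\Lambda$ is a deformation retract of $S$, and $\Pi=\pi_1(S)$ is free of countably infinite rank. We need a standard approximation lemma of Carleman type.

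**Lemma 1.** *Let $f$ and $\eta>0$ be continuous on $\Lambda$. There is a function $a$, holomorphic near $\Lambda$, with $|a-f|<\eta$ on $\Lambda$.*

*Proof.* Choose $\epsilon_j>0$ with $\sum_{j\ge k-1}\epsilon_j<\eta$ on $\Lambda\cap\{|z|\le k\}$ for every $k\ge1$. Put $a_0=0$, and note that $0\notin\Lambda$.

Suppose $a_{k-1}$ is rational, has no poles on $\Lambda$, and satisfies $|f-a_{k-1}|<\epsilon_{k-1}$ on $\Lambda\cap\{|z|=k-1\}$. Choose a continuous cutoff $\chi$ with $\chi=0$ for $|z|\le k-1$ and $\chi=1$ for $|z|\ge k$, such that
$$|(1-\chi)(f-a_{k-1})|<\epsilon_{k-1}\quad\text{on }\Lambda\cap\{k-1\le|z|\le k\}.$$
By Mergelyan's theorem, some rational function $s_k$ approximates $\chi(f-a_{k-1})$ within $\epsilon_k$ on $\{|z|\le k-1\}\cup(\Lambda\cap\{|z|\le k\})$. After a small perturbation it has no poles on $\Lambda$. Set $a_k=a_{k-1}+s_k$ and continue.

The $a_k$ converge to a meromorphic function with no poles on $\Lambda$, and it satisfies the required estimate. ∎

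### A bundle of tubes

We recall the local complexification of $G$. Let $G^c$ be the simply connected complex Lie group with Lie algebra $\mathfrak g\otimes\mathbb C$. Let $j$ be the natural local homomorphism from a neighbourhood of $e\in G$ to $G^c$. For $a\in G$, $g$ near $a$ and $y\in\mathfrak g$, put
$$\kappa_a(g,y)=j(a^{-1}g)\exp(iy).$$
Let $\mathfrak u\subset\mathfrak g$ be the set of $y$ such that $\kappa_e$ is a local diffeomorphism at $(e,y)$. It is open and contains $0$.

On overlaps, the maps $\kappa_a$ differ locally by left translations of $G^c$. They therefore define a complex structure on $T=G\times\mathfrak u$. Left multiplication by $G$ is holomorphic and has totally real orbits.

For $b\in G$ put $R_b(g,y)=(gb^{-1},\operatorname{Ad}_by)$. Let $\hat b$ be the automorphism of $G^c$ that integrates $\operatorname{Ad}_b$. Then $\kappa_{ab^{-1}}\circ R_b=\hat b\circ\kappa_a$ for $g$ near $a$. Hence $\mathfrak u$ is $\operatorname{Ad}(G)$-invariant, and $R_b$ is a holomorphic automorphism of $T$ commuting with left multiplication. The Maurer–Cartan form of $G^c$ gives a left-invariant holomorphic trivialization of the tangent bundle of $T$, in which $R_b$ acts by $\operatorname{Ad}_b$.

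Choose a homomorphism $\Pi\to G$ whose image meets every component of $G$. Let $\Pi$ act on $T$ through the maps $R_b$, and form the flat bundles
$$\pi:Y=\widetilde S\times_\Pi T\to S,\qquad E=\widetilde S\times_\Pi\mathfrak g\to S .$$
Then $Y$ is a complex manifold of dimension $n=d+1$. The group $G$ acts on it holomorphically, freely and properly, with totally real orbits, and preserves $\pi$. The map $Y\to Y/G$ is a real-analytic principal bundle, and $Y/G$ is a neighbourhood of the zero section of $E$. We regard functions on $S$ as functions on $Y$.

The vertical tangent bundle $\ker d\pi$ is equivariantly isomorphic to $\pi^*(E\otimes\mathbb C)$. Since $E\otimes\mathbb C$ is holomorphically trivial, $\ker d\pi$ has an invariant holomorphic frame $V_1,\dots,V_d$. Wedging the dual frame with $d\pi$ gives an invariant, nowhere vanishing holomorphic $n$-form $\nu$.

Let $M\subset Y$ be the preimage of the zero section, and put $M_\Lambda=M\cap\pi^{-1}(\Lambda)$. The monodromy permutes the components of $G$ transitively, so $M_\Lambda$ is connected.

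### A pseudoconvex neighbourhood of $M_\Lambda$

Let $q$ be the squared norm of a smooth Euclidean metric on $E$. At a point of $M$, the real Hessian of $q$ is nonnegative and has kernel $TM$. The fibres of $M\to S$ are totally real. So along $M$ the Levi form of $q$ is nonnegative, and it is positive on nonzero vertical vectors. Thus $q+|\pi|^2$ is strictly psh along $M$.

By invariance, there is a continuous $\eta:S\to(0,\frac12)$ such that the subset $\{q\le3\eta\}$ of $E$ lies in $Y/G$ and $q+|\pi|^2$ is strictly psh over it. By Lemma 1 there are a connected open set $S_0$ with $\Lambda\subset S_0\subset S$ and a function $a\in\mathcal O(S_0)$ such that
$$-\eta<\sigma:=|z|^2-\operatorname{Re}a<0\quad\text{on }S_0 .$$
Define
$$W=\{x\in\pi^{-1}(S_0):q+3\sigma<0\}.$$
It retracts fibrewise to $M\cap\pi^{-1}(S_0)$, so it is connected. For every $c\ge1$, the function $q+c\sigma$ is strictly psh on $W$.

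Let $\sigma_1\ge0$ be a smooth subharmonic exhaustion of $S_0$. The function
$$\psi=\sigma_1-(q+3\sigma)^{-1}$$
is invariant and strictly psh on $W$, and its sublevel sets are $G$-compact. This gives the following principle.

**(D)** *Given finitely many real functions and real $(1,1)$-forms on $W$ that are bounded on each $G$-compact set, there is a smooth convex increasing $\chi\ge0$ such that $\chi(\psi)$ dominates the functions and $i\partial\bar\partial\chi(\psi)$ dominates the forms.*

Here forms are measured in any invariant metric.

## 4. A holomorphic length function

We begin with a weighted word length; compare [HP].

**Lemma 2.** *There is a function $\ell:G\to[0,\infty)$, bounded on compact sets and with compact sublevel sets, such that $\ell(g^{-1})=\ell(g)$ and $\ell(gg')\le\ell(g)+\ell(g')$. Moreover, there are a countable set $\Gamma\subset G$ and a compact set $K\subset G$ with*
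$$G=\Gamma K,\qquad \sum_{\gamma\in\Gamma}e^{-\ell(\gamma)}<\infty .$$

*Proof.* Choose compact symmetric neighbourhoods $K_1\subset K_2\subset\cdots$ of $e$ whose interiors cover $G$. Cover $K_1K_j$ by $N_j$ left translates of $K_1$. Choose integers $w_j\ge j$ with $\sum N_je^{-w_j}<1$, and put
$$\ell(g)=\min\{w_{j_1}+\dots+w_{j_k}:k\ge0,\ g\in K_{j_1}\cdots K_{j_k}\}.$$
The properties in the first sentence are immediate.

The set $K_{j_1}\cdots K_{j_k}$ is covered by $N_{j_1}\cdots N_{j_k}$ left translates of $K_1$. For left Haar measure $\mu$ we obtain
$$\int e^{-\ell}d\mu\le\mu(K_1)\sum_{k\ge0}\Big(\sum_jN_je^{-w_j}\Big)^k<\infty .$$
Take $\Gamma$ maximal such that the sets $\gamma K_1$ are disjoint, and put $K=K_1^2$. Then $G=\Gamma K$. The series converges because $\ell\le\ell(\gamma)+w_1$ on $\gamma K_1$. ∎

Using local trivializations and a partition of unity on $W/G$, choose a smooth $\theta\ge0$ on $W$ with $\int_G\theta(k^{-1}x)\,d\mu(k)=1$ for all $x$, whose support meets each $G$-compact set in a compact set. Put
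$$\tau(x)=1+\int_G\ell(k)\,\theta(k^{-1}x)\,d\mu(k)\ \ge 1 .$$
Since $\tau(gx)=1+\int\ell(gk)\theta(k^{-1}x)\,d\mu(k)$, we have
$$|\tau\circ g-\tau|\le\ell(g),\qquad 
\sup_{g\in G}\|\tau\circ g-\ell(g)\|_{C^2(L)}<\infty\quad\text{for compact }L\subset W. \tag{1}$$
By Lemma 2, on each $G$-compact set the function $\tau$ is proper and $e^{-\tau}$ is integrable with respect to $dV$.

By (1) and (D), there are an invariant Kähler form $\Omega$ and an invariant smooth function $\varphi\ge\psi$ with
$$|\bar\partial\tau|_\Omega\le\tfrac14,\qquad 
\pm i\partial\bar\partial\tau\le\Omega,\qquad 
i\partial\bar\partial\varphi\ge4\Omega,\qquad 
\int_We^{-\varphi-\tau}dV<\infty. \tag{2}$$
Then $\varphi+\tau$ is a strictly psh exhaustion, so $W$ is Stein. We write $\operatorname{dist}$ for the distance defined by $\Omega$.

**Lemma 3.** *There is $u\in\mathcal O(W)$ such that $u-\tau$ is bounded on every $G$-compact set.*

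*Proof.* We use the twisting argument of Berndtsson–Charpentier [BC]. Let $v$ be the solution of $\bar\partial v=\bar\partial\tau$ of least norm for the weight $\varphi+\tau$. It exists by (H) and (2).

Fix $g\in G$, and put $\tau_g=\tau\circ g^{-1}$ and $w=\tau_g-\tau$. By (1), $w$ is bounded. Therefore $ve^{-w}$ is square integrable for the weight $\varphi+\tau-w$, and it is orthogonal to the holomorphic functions in that weighted space.

By (2) and invariance, $i\partial\bar\partial(\varphi+\tau-w)\ge\Omega$ and $|\bar\partial w|_\Omega\le\frac12$. Applying (H) to the minimal solution $ve^{-w}$ gives
$$I_g:=\int|v|^2e^{-\varphi-\tau_g}dV
\le\int|\bar\partial\tau-v\bar\partial w|_\Omega^2\,e^{-\varphi-\tau_g}dV
\le\frac18\int e^{-\varphi-\tau}dV+\frac12I_g .$$
Since $I_g$ is finite, it is bounded independently of $g$. So the functions $v\circ g$ are uniformly bounded in $L^2$ on each compact set.

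Put $u=\tau-v$. By (1) and the mean value inequality, the holomorphic functions $u\circ g-\ell(g)$ are uniformly bounded on each compact set. A second use of (1) proves the lemma. ∎

**Lemma 4.** *There are $f_1,f_2,\ldots\in\mathcal O(W)$ such that $\sum_j\sup_Q(|f_j|e^{\tau})<\infty$ for every $G$-compact $Q$. Moreover, for each compact $L$ there is $c>0$ such that, for $x\in L$, $v\in T_xW$ and $y\in GL$,*
$$\sup_j|f_j(x)|\ge c,\qquad \sup_j|df_j(v)|\ge c|v|,\qquad 
\sup_j|f_j(x)-f_j(y)|\ge c\min(1,\operatorname{dist}(x,y)). \tag{3}$$

*Proof.* Let $\mathcal E$ be the space of holomorphic functions $f$ such that $|f|e^\tau$ is bounded on every $G$-compact set. We first show that $\mathcal E$ realizes arbitrary 1-jets at two distinct points $x_1,x_2$.

Choose a smooth compactly supported $f_0$ that is holomorphic near these points and has the given jets. Choose a compactly supported $p$, smooth off the $x_i$, that equals $(2n+2)\log|z|$ in coordinates centred at each $x_i$. For large $A$, the weight $\phi=A\varphi-2\tau+p$ satisfies $i\partial\bar\partial\phi\ge\Omega$.

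Solve $\bar\partial v=\bar\partial f_0$ by (H). The singularities of the weight force the 1-jets of $v$ at the $x_i$ to vanish. Hence $f=f_0-v$ has the given jets, and $\int|f|^2e^{2\tau-A\varphi}dV<\infty$. By (1), $\int_L|f\circ g|^2dV\le C_Le^{-2\ell(g)}$ for each compact $L$. The mean value inequality gives $f\in\mathcal E$.

By second countability, some sequence $f_j\in\mathcal E$ has no common zero and separates points and tangent vectors. Multiplying the $f_j$ by small constants gives the summability. The first two inequalities in (3) follow by compactness.

For the third, note that $\sup_j|f_j(y)|\to0$ as $y\to\infty$ in $GL$. So the first inequality handles all $y$ outside a compact set $L'\supset L$. Finitely many of the $f_j$ give an injective immersion near $L'$, which is bi-Lipschitz on $L'$. This handles the remaining $y$. ∎

## 5. An embedding with exponential estimates

Fix $m\ge2d+2$. For a holomorphic map $F:W\to\mathbb C^m$, let $J$ be the $m\times d$ matrix with columns $V_1F,\dots,V_dF$. When $d=0$, all statements about $J$, and about the matrix $B$ below, are empty.

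**Proposition 5.** *There is a holomorphic $F:W\to\mathbb C^m$ such that, on each $G$-compact set $Q$, the following hold with constants depending on $Q$.*

(a) $e^{-C\tau}\le|F|\le Ce^{-\tau}$.

(b) $|Ja|\ge e^{-C\tau}|a|$ *for all $a\in\mathbb C^d$.*

(c) *For each $A\ge1$ there is $C_A$ with the following property. If $x,y\in Q$, $\pi(x)=\pi(y)$ and $\operatorname{dist}(x,y)\ge e^{-A(\tau(x)+\tau(y))}$, then*
$$|F(x)-F(y)|\ge e^{-C_A(\tau(x)+\tau(y))}.$$

The proof uses an elementary probabilistic lemma.

**Lemma 6.** *Let $P$ be a compact subset of a Riemannian manifold of real dimension $k<2m$. For $i$ in a countable set, let $P_i\subset P$ and $t_i\ge1$, with $\sum e^{-t_i}<\infty$. Let $H_i:P\to\mathbb C^m$ be random maps with a common deterministic Lipschitz constant. Suppose*
$$\mathbb P(|H_i(p)|\le\epsilon)\le(e^{C_0t_i}\epsilon)^{2m}\qquad(p\in P_i,\ \epsilon>0).$$
*Then almost surely there is $C$ such that $|H_i|\ge e^{-Ct_i}$ on $P_i$ for all $i$.*

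*Proof.* For $\epsilon<1$, the set $P_i$ contains an $\epsilon$-net with $O(\epsilon^{-k})$ points. Hence
$$\mathbb P\big(\inf\nolimits_{P_i}|H_i|<\epsilon\big)\le C_1e^{2mC_0t_i}\epsilon^{2m-k}\le C_1e^{2mC_0t_i}\epsilon .$$
Take $\epsilon=e^{-Ct_i}$ and sum over $i$. The sum tends to $0$ as $C\to\infty$. ∎

*Proof of Proposition 5.* Let the $\xi_{j\gamma}$ be independent and uniformly distributed in the unit ball $\mathbb B^m\subset\mathbb C^m$. Put
$$F=\sum_{j\ge1}\sum_{\gamma\in\Gamma}e^{-2\ell(\gamma)}\,(f_j\circ\gamma^{-1})\,\xi_{j\gamma}.$$
By (1), $e^{-\tau\circ\gamma^{-1}}\le e^{\ell(\gamma)}e^{-\tau}$. So Lemmas 2 and 4 give convergence and the upper bound in (a), with a deterministic constant. By Cauchy's estimates, each derivative of $F\circ g$ is bounded on compact sets, uniformly in $g$ and in the $\xi_{j\gamma}$.

Write $Q=\Gamma L$ with $L$ compact, and put $t_\gamma=1+\ell(\gamma)$. On $\gamma L$, the ratio $\tau/t_\gamma$ lies between two positive constants independent of $\gamma$. We apply Lemma 6 three times.

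* For (a), take $P_\gamma=P=L$ and $H_\gamma(x)=F(\gamma x)$. Here $k=2d+2$.
* For (b), take $P_\gamma=P=L\times\{|a|=1\}$ and $H_\gamma(x,a)=J(\gamma x)a$. Here $k=4d+1$.
* For (c), take $P=\{(x,y)\in L^2:\pi(x)=\pi(y)\}$. It lies in the manifold $W\times_SW$, so $k=4d+2$. Use indices $i=(\gamma,\gamma')$, with $t_i=t_\gamma+t_{\gamma'}$ and $H_i(x,y)=F(\gamma x)-F(\gamma'y)$. Let $P_i$ consist of those $(x,y)$ for which $(\gamma x,\gamma'y)$ satisfies the hypothesis of (c).

In each case $k<2m$, and $H_i(p)$ is a linear combination of the random vectors with scalar coefficients. By (3), for $p\in P_i$, the coefficient of some $\xi_{j\gamma}$ has modulus at least $e^{-C_0t_i}$. In the third case, for example, that coefficient is
$$e^{-2\ell(\gamma)}\big(f_j(x)-f_j(\gamma^{-1}\gamma'y)\big),$$
and $\operatorname{dist}(x,\gamma^{-1}\gamma'y)=\operatorname{dist}(\gamma x,\gamma'y)$. Conditioning on all the other random vectors gives the probability bound required in Lemma 6.

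It suffices to treat countably many $Q$ and integer $A$. So almost every $F$ has all the stated properties. ∎

Fix such a map $F$.

**Lemma 7.** *There is a holomorphic $d\times m$ matrix $B$ on $W$ with $BJ=I_d$, such that $\|B\|\le e^{C_Q\tau}$ on each $G$-compact set $Q$.*

*Proof.* For each set $I$ of $d$ row indices, let $p_I:\mathbb C^m\to\mathbb C^d$ be the coordinate projection, and put $\Delta_I=\det(p_IJ)$. Then $|\Delta|^2=\det(J^*J)$. On each $G$-compact set, $|\Delta|$ is bounded above, and by (b) it is at least $e^{-dC\tau}$. By (D), there is a smooth convex increasing $\chi_1\ge0$ with
$$|\Delta|^{-2(n+2)}\le e^{\chi_1(\psi)\tau}.$$

The form $i\partial\bar\partial(\chi_1(\psi)\tau)$ is the sum of $\tau\, i\partial\bar\partial\chi_1(\psi)\ge0$ and a form that is bounded on $G$-compact sets. By (D) again, $\chi_1(\psi)\tau+\chi_2(\psi)$ is psh for some $\chi_2\ge0$. By (2), we may apply (S) with
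$$\phi=\chi_1(\psi)\tau+\chi_2(\psi)+\varphi+\tau .$$
We obtain holomorphic $b_I$ with $\sum b_I\Delta_I=1$ and $\int_L|b\circ g|^2dV\le e^{C_L(1+\ell(g))}$ for each compact $L$. The mean value inequality gives $|b|\le e^{C_Q\tau}$ on $Q$.

Take $B=\sum_Ib_I\operatorname{adj}(p_IJ)\,p_I$, where $\operatorname{adj}$ denotes the adjugate matrix. ∎

## 6. The bounded realization

Consider the following map between manifolds of the same dimension:
$$\Psi:W\times\mathbb C^m\to\mathbb C\times\mathbb C^m\times\mathbb C^d,\qquad 
\Psi(x,w)=\big(\pi(x),\,F(x)+w,\,B(x)w\big).$$

**Lemma 8.** *For each $G$-compact $Q$ there is $R$ such that $\Psi$ is injective on $\{(x,w):x\in Q,\ |w|\le e^{-R\tau(x)}\}$.*

*Proof.* The constants $C,C_1,C_2,C_3$ below depend only on $Q$. We shall choose first $A$, and then $R$, large.

Suppose $\Psi(x,w)=\Psi(y,w')$ for two points of the set, with $t:=\tau(x)\le\tau(y)$. Then $\pi(x)=\pi(y)$ and
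$$F(y)-F(x)=w-w',\qquad B(x)w=B(y)w',\qquad |w|,|w'|\le e^{-Rt}. \tag{4}$$
For large $R$, (a) gives $\frac12e^{-Ct}\le|F(y)|\le Ce^{-\tau(y)}$. Hence $\tau(x)+\tau(y)\le C_1t$. If also $R>C_AC_1+1$, then (c) and (4) force
$$\operatorname{dist}(x,y)<e^{-At}.$$

Write $Q=GL$ with $L$ compact, and choose $g$ with $g^{-1}x\in L$. Cover $L$ by finitely many coordinate polydiscs with coordinates $(\pi,s)$, $s\in\mathbb C^d$, each relatively compact in a larger chart. For large $A$, the points $g^{-1}x$ and $g^{-1}y$ lie in one of these polydiscs. The distance $\delta$ between their $s$-coordinates is at most $C_2e^{-At}$.

Apply Cauchy's estimates and Taylor's formula to $F\circ g$ and $B\circ g$. Since the frame $V_1,\dots,V_d$ is invariant, there is $a\in\mathbb C^d$ with $\delta\le C_2|a|$ such that
$$|F(y)-F(x)-J(x)a|\le C_2\delta^2,\qquad 
\|B(x)\|\le e^{C_2t},\qquad \|B(y)-B(x)\|\le e^{C_2t}\delta .$$
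By (4),
$$B(x)\big(F(y)-F(x)\big)=\big(B(y)-B(x)\big)w'.$$
Since $B(x)J(x)a=a$, these estimates give
$$\delta\le e^{C_3t}\big(e^{-At}+e^{-Rt}\big)\,\delta .$$
For $A,R>C_3+1$ this implies $\delta=0$. Thus $x=y$ and $w=w'$. ∎

**Proposition 9.** *Let $N\ge3d+3$. There is a connected open set $S_1$ with $\Lambda\subset S_1\subset S_0$ for which the connected manifolds*
$$X=\{x\in\pi^{-1}(S_1):q+2\sigma<0\},\qquad Z=X\times\mathbb B^{N-n}$$
*have the following properties.*

1. *There is $U\in\mathcal O(X)$ with $\operatorname{Re}U\ge\tau+|\pi|$.*
2. *There is a biholomorphism $\Phi$ of $Z$ onto a bounded domain in $\mathbb C^N$.*
3. *If $N\ge3d+4$, then $\Phi$ can be chosen with $0<|\Phi|\le6e^{-\operatorname{Re}U}$.*

*Proof.* Take $m=2d+2$ if $N=3d+3$, and $m=N-n-1$ otherwise.

Let $X_0=\{q+2\sigma\le0\}\subset W$. Its part over any compact subset of $S_0$ is $G$-compact. Also, $\Psi$ separates points lying over different points of $S_0$. By Proposition 5 and Lemmas 3, 7 and 8, there is therefore a continuous function $c:S_0\to[1,\infty)$ such that
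$$|F|\le c,\qquad|u-\tau|\le c,\qquad\|B\|\le e^{c\tau}\qquad\text{on }X_0,$$
and such that $\Psi$ is injective on $\{(x,w):x\in X_0,\ |w|\le e^{-c\tau}\}$.

Apply Lemma 1 twice. On a connected neighbourhood $S_1\subset S_0$ of $\Lambda$ we obtain holomorphic functions $a_1,a_2$ with
$$\operatorname{Re}a_1>c,\qquad\operatorname{Re}a_2>c|a_1|+c+|z| .$$
Put $U=a_1u+a_2$ and $h=e^{-U}$. On $X$ we have $\operatorname{Re}U\ge c\tau+|\pi|$, which proves assertion 1.

Define the Cayley-type map
$$\Phi_0(x,\zeta)=\Big(\frac1{\pi(x)-3i},\ \ e^{-a_2(\pi(x))}\big(F(x)+h(x)\zeta\big),\ \ h(x)B(x)\zeta\Big)$$
on $X\times\mathbb B^m$. Each of its three blocks has norm at most $1$. Its value determines $\Psi(x,h(x)\zeta)$, and $0<|h|\le e^{-c\tau}$. So $\Phi_0$ is injective.

If $N=3d+3$, take $\Phi=\Phi_0$. Otherwise put
$$\Phi(x,\zeta,\zeta_0)=h(x)(2+\zeta_0)\cdot\big(1,\Phi_0(x,\zeta)\big),\qquad(\zeta,\zeta_0)\in\mathbb B^{m+1}.$$
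Dividing by the first coordinate recovers $\Phi_0(x,\zeta)$, hence $(x,\zeta)$. The first coordinate then recovers $\zeta_0$. So $\Phi$ is injective, and it satisfies assertion 3.

An injective holomorphic map between manifolds of equal dimension is a biholomorphism onto an open set. This proves assertion 2. ∎

## 7. The domain and its automorphisms

Identify $Z$ with the bounded domain $\Phi(Z)$. From now on $\zeta$ denotes the whole coordinate in $\mathbb B^{N-n}$, on which $G$ acts trivially. The quotient map $\varpi:Z\to\Sigma=Z/G$ is a real-analytic principal bundle with totally real fibres. Put $n'=\dim_{\mathbb R}\Sigma=2N-d$.

### Admissible defining functions

Cover $\partial S_1$ by discs $\{|z-z_j|<\epsilon_j\}$ with $z_j\in\partial S_1$, such that the doubled discs form a locally finite family and miss $\Lambda$. Let $\chi$ be smooth, convex and nondecreasing, with $\chi=0$ on $(-\infty,0]$ and $\chi(\log2)\ge1$. Then
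$$\lambda(z)=\sum_j\chi\Big(\log\frac{2\epsilon_j}{|z-z_j|}\Big)\ge0$$
is smooth and subharmonic on $S_1$. It vanishes on $\Lambda$ and is at least $1$ near $\partial S_1$.

The invariant function
$$r_0=q+\sigma+\lambda+|\zeta|^2$$
is strictly psh on $Z$. Call a smooth invariant function $r$ *admissible* if it is strictly psh on $Z$ and $|r-r_0|<-\sigma/2$. The admissible functions form a nonempty open subset of $C^\infty(\Sigma)$ in the strong $C^2$ topology.

An admissible $r$ is negative on $M_\Lambda\times\{0\}$. On $\{r\le0\}$ we have
$$q+\lambda+|\zeta|^2<-\tfrac32\sigma<\tfrac34. \tag{5}$$
So each set $\{r\le0,\ |\pi|\le C\}$ is $G$-compact in $Z$. Since $\operatorname{Re}U\ge\tau+|\pi|$, it follows that
$$\operatorname{Re}U\ \text{ is positive and proper on }\ \{r\le0\}. \tag{6}$$

### A generic boundary

The next lemma is an invariant version of Poincaré's count of jets.

**Lemma 10.** *There is a real-analytic admissible $r$ such that:*

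(i) *$dr\ne0$ on $H=\{r=0\}$;*

(ii) *if $f$ is a germ of a biholomorphism at $p\in H$ that maps the germ of $H$ into $H$, then $f(p)\in Gp$.*

*Proof.* Embed $\Sigma$ as a closed analytic submanifold of a Euclidean space with coordinates $y$. Choose a real-analytic admissible $r_1$. Consider
$$r=r_1+\beta\sum_\alpha\xi_\alpha\frac{y^\alpha}{\alpha!},$$
where $\alpha$ runs over all multi-indices and the $\xi_\alpha$ are independent and uniform in $[-1,1]$. The series are entire and locally uniformly bounded in $C^2$.

Choose $\beta>0$ real-analytic and so small in the strong $C^2$ topology that every such $r$ is admissible. To obtain $\beta$, sum a partition of unity with sufficiently small positive coefficients, and approximate the result analytically. The span $\mathcal S$ of the functions $\beta y^\alpha$ realizes arbitrary finite jets at any two distinct points of $\Sigma$.

*Observation.* Let $\mathcal P$ be a manifold of dimension less than $K$. Let $T_p:C^\infty(\Sigma)\to\mathbb R^K$, $p\in\mathcal P$, be a smooth family of linear maps, each depending on jets of a fixed order at one or two points. If $T_p(\mathcal S)=\mathbb R^K$ for all $p$, then almost surely $T_pr\ne0$ for all $p$.

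Indeed, on a compact neighbourhood of a given parameter, some fixed $K$ of the vectors $T_p(\beta y^\alpha)$ form a basis. Fix all the other coefficients. The equation $T_pr=0$ then expresses the $K$ chosen coefficients as a smooth function of $p$, and the image of this function has measure zero. Fubini's theorem and a countable cover of $\mathcal P$ prove the observation.

Cover $\Sigma$ by countably many coordinate patches $O\subset\mathbb R^{n'}$ with smooth sections $\iota:O\to Z$ of $\varpi$. The observation, applied to $T_y\rho=(\rho(y),d\rho(y))\in\mathbb R^{n'+1}$, gives (i) almost surely.

For (ii), fix a large integer $k$. Let $\mathcal P$ be the open set of triples $(y,P,\mu)$ such that:

* $y\in O$;
* $P:\mathbb C^N\to\mathbb C^N$ is a holomorphic polynomial map of degree at most $k$, with $P(\iota(y))\in Z$ and $y':=\varpi(P(\iota(y)))\ne y$;
* $\mu$ is a real polynomial on $O$ of degree at most $k-1$, with $\mu(y)\neq0$.

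Writing $j^k_y$ for the $k$-jet at $y$, define
$$T_{(y,P,\mu)}\rho=j^k_y\big(\rho\circ\varpi\circ P\circ\iota-\mu\rho\big)\in\mathbb R^K,\qquad K=\binom{n'+k}{k}.$$
This map sends $\mathcal S$ onto $\mathbb R^K$: prescribe the zero $k$-jet at $y'$ and an arbitrary $k$-jet at $y$. Moreover,
$$K-\dim\mathcal P=\binom{n'-1+k}{k}-2N\binom{N+k}{k}-n'.$$
This is positive for large $k$, because $n'-1=2N-d-1>N$. So we can fix an $r$ that satisfies (i) and has $T_{(y,P,\mu)}r\ne0$ for all triples and all patches.

Suppose $f$ and $p$ violate (ii). Precomposing $f$ with an element of $G$, we may assume $p=\iota(y)$ for some patch. By (i), $r\circ f=\tilde\mu r$ near $p$, with $\tilde\mu$ smooth and $\tilde\mu(p)\ne0$. Let $P$ be the Taylor polynomial of $f$ at $p$ of degree $k$. Let $\mu$ be the Taylor polynomial of $\tilde\mu\circ\iota$ at $y$ of degree $k-1$. Then $(y,P,\mu)\in\mathcal P$. Since $r(y)=0$, we get $T_{(y,P,\mu)}r=0$, a contradiction. ∎

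### Proof of the Theorem

Take $r$ as in Lemma 10. Let $D$ be the component of $\{r<0\}$ that contains the connected invariant set $M_\Lambda\times\{0\}$. Then $D$ is a bounded invariant domain, and $G$ acts on it freely and properly with totally real orbits.

Put $H_0=\partial D\cap Z$. By (5), $Z\setminus D$ has interior points. Since $Z$ is connected, $H_0\ne\emptyset$. Near each point of $H_0$, the boundary of $D$ is real-analytic and strictly pseudoconvex.

**Assertion (3).** Let $N\ge3d+4$. By (6) and Proposition 9, a sequence in $D$ with no limit point in $Z$ tends to $0\in\mathbb C^N$. Hence $\partial D\subset H_0\cup\{0\}$.

**Assertion (2).** By (6), the function $\max\{r,-\operatorname{Re}(1/U)\}$ is a negative continuous psh exhaustion of $D$. So $D$ is hyperconvex.

Let $(p_j)$ be a Cauchy sequence for the Kobayashi distance of $D$. Since $U$ maps $D$ to the right half-plane, the sequence $U(p_j)$ is bounded. By (6), a subsequence of $(p_j)$ converges to a point of $D\cup H_0$. By (B), the limit is not in $H_0$. So the Cauchy sequence converges in $D$.

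**Assertion (1).** Let $f\in\operatorname{Aut}(D)$. We claim that there is a sequence $p_j\to p\in H_0$ such that $f(p_j)$ converges to a point $p'\in Z$.

If there is none, then by (6) the function $e^{-U\circ f}$ tends to $0$ at every point of $H_0$. Extended by zero, it is continuous on $Z$, hence holomorphic by Radó's theorem. It vanishes on an open set but nowhere on $D$, which is impossible. This proves the claim.

Since $f$ is proper, $p'\in H_0$. By (B), applied to $f$ and $f^{-1}$, the map $f$ extends biholomorphically to a neighbourhood of $p$. The extension maps a connected neighbourhood $H_1$ of $p$ in $H_0$ into $H_0$. By Lemma 10(ii),
$$f(x)=g(x)\,x\qquad(x\in H_1)$$
for a map $g:H_1\to G$. This map is smooth because $\varpi$ is a principal bundle.

Fix $x_0\in H_1$ and put $f_0=g(x_0)^{-1}\circ f$, so that $f_0(x_0)=x_0$. For $v\in T_{x_0}H_1$, the vector $df_0(v)-v$ is the infinitesimal action at $x_0$ of $g(x_0)^{-1}dg(v)\in\mathfrak g$. In particular it is tangent to the orbit $Gx_0$.

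The map $df_0-\mathrm{id}$ is complex linear and the orbit is totally real. So this map vanishes on the complex tangent space of $H_1$ at $x_0$. Since the action is free, $dg$ vanishes there too.

By strict pseudoconvexity, the complex tangential vector fields and their brackets span $TH_1$. Hence $g$ is constant. Thus $f$ agrees with an element of $G$ on a real hypersurface. By the identity theorem it agrees with that element near $p$, and then on all of $D$.

The natural map $G\to\operatorname{Aut}(D)$ is therefore a continuous bijective homomorphism. Its inverse is continuous because the action is free and proper. So it is an isomorphism of Lie groups. ∎

The Corollary follows from the Theorem and Cartan's theorem; its last sentence is the case $d=0$, $N=3$.

## References

[BC] B. Berndtsson, Ph. Charpentier, *A Sobolev mapping property of the Bergman kernel*, Math. Z. 235 (2000), 1–10.

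[BD] E. Bedford, J. Dadok, *Bounded domains with prescribed group of automorphisms*, Comment. Math. Helv. 62 (1987), 561–572.

[D] J.-P. Demailly, *Complex Analytic and Differential Geometry*, online book, 2012.

[FIK] S. Fu, A. V. Isaev, S. G. Krantz, *Examples of domains with non-compact automorphism groups*, Math. Res. Lett. 3 (1996), 609–617.

[FR] F. Forstnerič, J.-P. Rosay, *Localization of the Kobayashi metric and the boundary continuity of proper holomorphic mappings*, Math. Ann. 279 (1987), 239–252.

[H] M. W. Hirsch, *Differential Topology*, Springer, 1976.

[HP] U. Haagerup, A. Przybyszewska, *Proper metrics on locally compact groups, and proper affine isometric actions on Banach spaces*, preprint, 2006.

[K] S.-J. Kan, *Complete hyperbolic Stein manifolds with prescribed automorphism groups*, Comment. Math. Helv. 82 (2007), 371–383.

[S] H. Skoda, *Morphismes surjectifs de fibrés vectoriels semi-positifs*, Ann. Sci. École Norm. Sup. 11 (1978), 577–611.

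[ST1] G. Shabat, A. Tumanov, *Non-linear Lie groups that can be realized as automorphism groups of bounded domains*, arXiv:2406.09600.

[ST2] G. Shabat, A. Tumanov, *Realizing semisimple Lie groups as holomorphic automorphism groups of bounded domains*, arXiv:2504.03134.

[SZ] R. Saerens, W. R. Zame, *The isometry groups of manifolds and the automorphism groups of domains*, Trans. Amer. Math. Soc. 301 (1987), 413–429.

[TS] A. E. Tumanov, G. B. Shabat, *Realization of linear Lie groups by biholomorphic automorphisms of bounded domains*, Funct. Anal. Appl. 24 (1990), 255–257.

[W1] J. Winkelmann, *Realizing countable groups as automorphism groups of Riemann surfaces*, Doc. Math. (2002).

[W2] J. Winkelmann, *Realizing connected Lie groups as automorphism groups of complex manifolds*, Comment. Math. Helv. 79 (2004), 285–299.
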